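\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sbar}{\bar\sigma}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\rv}{r^{\mathrm v}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Multicriticality of the planar voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider symmetric nonlinear voter models on $\Z^2$ at a small distance $\eps$ from the linear one. Their order--disorder transition has been conjectured to take place on a codimension-one manifold of voter-like rules. We show that there is no such manifold on which voter-like behavior holds uniformly near the voter model. The transition occupies a window of width $\eps(\log 1/\eps)^{-7}$ and is governed by a quintic reaction--diffusion equation. In the limit $\eps\to0$, it either is discontinuous or splits in two, according to the sign of the fourth difference of the flip rates. We also show that the voter model has infinitely many relevant symmetric perturbations.
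\end{abstract}

\section{Introduction}

We consider the spin system $(\sigma_t)_{t\ge0}$ on $\{-1,1\}^{\Z^2}$ in which the spin at $x$ flips at rate
\begin{equation}\label{eq:model}
r_{n_x(\sigma)},\qquad\text{where}\quad n_x(\sigma):=\#\{y:|y-x|=1,\ \sigma(y)\ne\sigma(x)\}.
\end{equation}
We take $r_0=0$, so both constant configurations are absorbing, and we call $r=(r_1,\dots,r_4)$ a \emph{rule}. The voter model is the rule $\rv_n=n/4$. Unless we specify otherwise, the initial spins are independent with mean $m_0\in(-1,1)$. The magnetization and the interface density are
\[
m(t):=\E\,\sigma_t(0)\qquad\text{and}\qquad \rho(t):=\PP\big(\sigma_t(0)\neq\sigma_t(e_1)\big).
\]
A rule \emph{coexists} if $\liminf_{t\to\infty}\rho(t)>0$ for every $m_0\in(-1,1)$. The voter model narrowly fails to coexist, since it satisfies
\begin{equation}\label{eq:voterlaw}
m(t)=m_0\qquad\text{and}\qquad\rho(t)\sim\frac{\pi(1-m_0^2)}{2\log t}.
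\end{equation}

On the basis of simulations of \eqref{eq:model}, Dornic, Chat\'e, Chave, and Hinrichsen \cite{DCCH} conjectured that this behavior is universal. In their picture, ordered and disordered rules are separated by a codimension-one manifold through $\rv$, on which both $\rho$ and $m$ decay logarithmically. This is known as the generalized voter class. Droz, Ferreira, and Lipowski \cite{DFL} then observed that the transition splits in two for some models of longer range. This led Al Hammal, Chat\'e, Dornic, and Mu\~noz \cite{ACDM} to ask whether voter-like transitions fill a manifold of codimension one or occur only at special points. Their simulations of a Langevin equation favored a manifold. Simulations of Rodrigues, Chatelain, Tom\'e, and de Oliveira \cite{RCTO} on the triangular lattice favored the opposite answer, with a discontinuous transition on one side of the voter point and a split transition on the other. The intermediate phase was too narrow to measure precisely. They predicted that its width is linear in the distance to the voter point, up to undetermined logarithmic corrections.

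In dimensions $d\ge3$, Cox, Durrett, and Perkins \cite{CDP} analyzed perturbations of the voter model through a reaction--diffusion limit. Their reaction term is an average over the nontrivial voter equilibria, which do not exist in the plane. For $d=2$, Cox, Merle, and Perkins \cite{CMP} and Cox and Perkins \cite{CP} obtained super-Brownian limits. They deduced coexistence for classes of models in which a three-particle coefficient $\Theta_3$ is positive. These results do not reach the transition, where the three-particle contribution cancels.

Here we determine what remains after this cancellation. The relevant quantity is the fourth difference
\[
b(r):=r_4-4r_3+6r_2-4r_1,
\]
which vanishes at $\rv$. Throughout, we write $\ell:=\log(1/\eps)$.

\begin{theorem}\label{thm:dichotomy}
For all $K,\delta>0$, there exists $\eps_0>0$ with the following property. Let $r$ be a rule such that $\eps:=|r-\rv|_\infty\in(0,\eps_0)$ and $|b(r)|\ge\eps\ell^{-K}$. Then at least one of the following holds.
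\begin{enumerate}
\item[(i)] The rule coexists.
\item[(ii)] For $m_0=3/5$, there is a time $t\ge1/\eps$ at which $m(t)\ge1-\delta$ and $\rho(t)\log t\le\delta$.
\end{enumerate}
\end{theorem}

Thus none of these rules has both $\rho(t)\to0$ and nonincreasing magnetization. Likewise, given $c,C,t_0>0$, none that is close enough to $\rv$ satisfies $c\le\rho(t)\log t\le C$ for all $t\ge t_0$ when $m_0=3/5$. The theorem covers entire segments that join rules which retain their magnetization forever to disordered rules (Remark~\ref{rem:segment}), and a separating manifold must cross these segments.

We next describe the transition itself. We cross it in the direction $g_n:=n(4-n)$, for which $b(g)=0$. To select a sign, we allow a \emph{field} $h\ge0$, which adds $hn_x/4$ to the flip rate of each negative spin.

\begin{theorem}\label{thm:window}
Fix $q\in\R^4$ with $b(q)\ne0$. There exist $c_1,c_2>0$ and numbers
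\[
a_\eps=O(1),\qquad\lambda_\eps\sim c_1\ell^{-7},\qquad h_\eps\sim c_2\,\eps\ell^{-9}
\]
such that the following holds. Given $\alpha\in\R$ and $\eta\ge0$, consider the rule
\begin{equation}\label{eq:window}
r=\rv+\eps\big[q+(a_\eps+\alpha\lambda_\eps)g\big]
\end{equation}
in the field $\eta h_\eps$, and define
\[
u_*(\alpha):=\begin{cases}\mathbf 1\{\alpha\le1/3\}&\text{if }b(q)>0,\\[2pt]
\min\big\{1,\sqrt{\max\{-\alpha,0\}}\big\}&\text{if }b(q)<0.\end{cases}
\]
Then for every $m_0\in(-1,1)$,
\begin{equation}\label{eq:phase}
\lim_{\eta\downarrow0}\ \limsup_{\eps\downarrow0}\ \limsup_{t\to\infty}\Big(|m(t)-u_*|+\Big|\frac{2\ell}{\pi}\rho(t)-(1-u_*^2)\Big|\Big)=0.
\end{equation}
In zero field, the rule \eqref{eq:window} coexists for all small $\eps$ if $u_*<1$. If $u_*=0$, then \eqref{eq:phase} also holds with $\eta=0$.
\end{theorem}

When $b(q)>0$, the magnetization and the normalized interface density both jump at $\alpha=1/3$. When $b(q)<0$, they vary continuously through a partially ordered regime $-1<\alpha<0$, whose width is of order $\eps\ell^{-7}$. This is the scenario of \cite{RCTO}, with the logarithmic correction identified.

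These statements have two limitations. Theorem~\ref{thm:dichotomy} disproves the conjecture of \cite{DCCH} if voter-like behavior is to hold uniformly near $\rv$, or if $m$ is to decay monotonically. It does not exclude a rule that first orders as in (ii) and returns to logarithmic coarsening at some later time. Also, the field in \eqref{eq:phase} is removed after $\eps\to0$, so we do not prove a discontinuity or spontaneous symmetry breaking at fixed $\eps$.

Both theorems follow from results on general perturbations. Consider nonnegative flip rates
\begin{equation}\label{eq:general}
c_x(\sigma)=\tfrac14n_x(\sigma)+\eps\chi^\eps\big(\sigma(x+\cdot)\big).
\end{equation}
We assume that the functions $\chi^\eps$ are uniformly bounded, vanish on the two constant configurations, and depend only on the spins in a fixed finite set $\cN$. We take $\cN$ to contain the origin and its four neighbors. Let $\E^{\mathrm v}_u$ denote expectation for the voter model with $m_0=u$, and define
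\[
\tau:=\eps^{-1}e^{-\sqrt\ell},\qquad f^\eps(\sigma):=-2\sigma(0)\chi^\eps(\sigma),\qquad F^\eps(u):=\E^{\mathrm v}_uf^\eps(\sigma_\tau).
\]
Then $F^\eps$ is a polynomial of degree at most $|\cN|$ that vanishes at $\pm1$. Our hypothesis is that there are times $T=T_\eps$, a constant $K$, and a polynomial $F$ such that
\begin{equation}\label{eq:H}\tag{H}
\ell^{-K}\le\eps T\le\ell^K\qquad\text{and}\qquad\eps TF^\eps\to F\quad\text{coefficientwise}.
\end{equation}
Here and below, $\eps$ may tend to zero along a sequence. Let $X$ be the rate-one simple random walk on $\Z^2$, with generator $\Delta$ and transition kernel $p_t$. We observe the spins through the local average $\sbar:=p_\tau\sigma$.

\begin{theorem}\label{thm:hydro}
Assume \eqref{eq:H}. Given a deterministic configuration $\sigma_0$, let $v$ solve
\begin{equation}\label{eq:RD}
\partial_tv=\Delta v+T^{-1}F(v)\quad\text{on }\Z^2
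\end{equation}
with $v_0=\sbar_0$. Then for every $S>0$,
\[
\lim_{\eps\downarrow0}\ \sup_{\sigma_0}\ \sup_{t\le ST,\ x\in\Z^2}\E|\sbar_t(x)-v_t(x)|=0.
\]
Moreover, every polynomial $F$ with $F(\pm1)=0$ arises in \eqref{eq:H} from some perturbation. If $F$ is odd, the rates can be taken invariant under $\sigma\mapsto-\sigma$.
\end{theorem}

After diffusive rescaling, \eqref{eq:RD} becomes $\partial_tU=\frac14\nabla^2U+F(U)$ on $\R^2$. The last assertion thus exhibits infinitely many relevant symmetric directions at the voter model.

Long times are governed by the potential $W(u):=-\int_0^uF$. Let $u_-$ and $u_+$ be its smallest and largest minimizers on $[-1,1]$.

\begin{theorem}\label{thm:long}
Assume \eqref{eq:H}, and suppose that the rates \eqref{eq:general} are attractive. Then
\[
\lim_{\eps\downarrow0}\ \sup_{m_0\in(-1,1)}\ \limsup_{t\to\infty}\ \E\dist\big(\sbar_t(0),[u_-,u_+]\big)=0.
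\]
\end{theorem}

The exponents above have a simple origin. Let $Q_t(A)$ be the probability that independent copies of $X$ started from the points of $A$ do not meet by time $t$. By \cite[Proposition~1.3]{CMP}, each finite $A\subset\Z^2$ with $|A|\ge2$ has a constant $K_A\in(0,\infty)$ such that
\begin{equation}\label{eq:CMP}
Q_t(A)\sim K_A(\log t)^{-|A|(|A|-1)/2}\qquad\text{as }t\to\infty.
\end{equation}
Classically, $K_{\{0,e_1\}}=\pi$. Clustering therefore damps the cubic part of the drift by $\ell^{-3}$ and the quintic part by $\ell^{-10}$. The same exponents appear in the field theory of Cardy and T\"auber \cite{CT}. Logarithmic damping only delays the effect of a drift, so tuning away the cubic term exposes the quintic one.

The difficulty is that the surviving term is far smaller than the terms that cancel. We therefore prove a local equilibrium estimate whose error is small relative to whatever survives (Proposition~\ref{prop:local}). The remaining steps adapt known methods. We compare with the voter model over short time intervals, as in \cite{CP}. In a mild formulation, we replace a local nonlinearity by a renormalized function of a heat-kernel average, as Dunlap and Graham \cite{DG} do for planar stochastic heat equations. We then reach long times by a block argument of the type used in \cite{DN,CDP}.

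\section{Local equilibrium}

This section concerns the voter model alone. The constants $c,C>0$ may change from line to line. We use the following standard random walk bounds (see, e.g., \cite{LL}):
\begin{align}
&p_t(x)\le\frac{C}{1+t+|x|^2}\quad\text{and}\quad p_t(0)\ge\frac c{1+t},\label{eq:hk1}\\
&\|p_s(\cdot-x)-p_t\|_1\le C\Big(\frac{|x|}{\sqrt s}+\frac{t-s}s\Big)&&\text{for }1\le s\le t,\label{eq:hk2}\\
&\mathrm P_0\Big(\sup_{s\le t}|X_s|\ge z\sqrt t\Big)\le Ce^{-cz^2}&&\text{for }0\le z\le\sqrt t.\label{eq:hk3}
\end{align}

For finite $A\subset\Z^2$, let $\sigma^A:=\prod_{x\in A}\sigma(x)$. Given $f=\sum_A\hat f(A)\sigma^A$, we define
\[
\|f\|:=\sum_A|\hat f(A)|\qquad\text{and}\qquad f^\circ(u):=\sum_A\hat f(A)u^{|A|}.
\]
The norm $\|\cdot\|$ is submultiplicative and dominates the supremum norm. The \emph{symbol} $f^\circ(u)$ is the mean of $f$ under the product law of mean $u$. For a polynomial $G$, let $|G|$ be the sum of the absolute values of its coefficients. The function $\pi_t(\sigma):=p_t\sigma(0)$ has norm one, so $\|G(\pi_t)\|\le|G|$.

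Let $P_t$ be the voter semigroup. Start coalescing walks from the points of $A$, and let $A_t$ be the set of sites occupied by an odd number of them at time $t$. By duality \cite[Chapter~V]{Lig},
\begin{equation}\label{eq:dual}
P_t\sigma^A=\sum_{A'}\mathrm P(A_t=A')\,\sigma^{A'}.
\end{equation}
In particular, $P_t$ increases neither the norm nor the degree.

For the rest of the section, $f$ depends only on the spins in $\cN$ and satisfies $\|f\|\le1$. We write $F_s:=(P_sf)^\circ$ and $L:=\log t$. Constants do not depend on $f$. We first consider a polylogarithmic range of times.

\begin{lemma}\label{lem:step}
For each integer $J\ge1$, there exists $C<\infty$ such that for all large $t$ and all $s,s'$ with $s\ge tL^{-3J}$ and $sL^3\le s'\le t$,
\begin{equation}\label{eq:step}
|F_{s'}-F_s|+\|P_{s'}f-F_s(\pi_{s'})\|\le CL^{-1/2}\|P_sf\|+CL^{-J}.
\end{equation}
\end{lemma}

\begin{proof}
Call a set \emph{regular} if its points lie within $L\sqrt s$ of the origin and at mutual distance at least $L^{-J}\sqrt s$. We can construct the coalescing walks from independent ones so that distinct points of $A_s$ are the positions of distinct independent walks. Then \eqref{eq:dual}, \eqref{eq:hk1}, and \eqref{eq:hk3} give
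\begin{equation}\label{eq:irregular}
\sum_{A\text{ irregular}}|\widehat{P_sf}(A)|\le\max_{A\subset\cN}\mathrm P(A_s\text{ is irregular})\le CL^{-J}.
\end{equation}

Now let $A$ be regular with $|A|\le|\cN|$. If $z$ is the difference of two distinct points of $A$, then $|z|^2\ge tL^{-5J}$. By the strong Markov property and \eqref{eq:hk1}, the corresponding walks meet by time $t$ with probability at most
\[
\frac{\int_0^{2t}p_{2w}(z)\dd w}{\int_0^tp_{2w}(0)\dd w}\le\frac{C\log L}L.
\]
If no two walks meet, the coalescing and independent systems agree. Hence
\begin{equation}\label{eq:nocollision}
\big|(P_{s'-s}\sigma^A)^\circ-u^{|A|}\big|+\Big\|P_{s'-s}\sigma^A-\prod_{x\in A}p_{s'-s}\sigma(x)\Big\|\le\frac{C\log L}L.
\end{equation}
For $x\in A$, we have $|x|\le L\sqrt s\le L^{-1/2}\sqrt{s'}$. So \eqref{eq:hk2} yields $\|p_{s'-s}\sigma(x)-\pi_{s'}\|\le CL^{-1/2}$. By submultiplicativity, we can replace the product in \eqref{eq:nocollision} by $\pi_{s'}^{|A|}$ at a cost of $CL^{-1/2}$.

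We now expand $P_{s'}f=\sum_A\widehat{P_sf}(A)\,P_{s'-s}\sigma^A$. The regular sets contribute at most $CL^{-1/2}\|P_sf\|$ to the left side of \eqref{eq:step}, and \eqref{eq:irregular} controls the others.
\end{proof}

The error in \eqref{eq:step} involves the norm of $P_sf$. Iteration shows that this norm is controlled by the symbol, however much cancellation has occurred.

\begin{proposition}\label{prop:local}
For each integer $M\ge1$, there exists $C<\infty$ such that for all large $t$,
\[
\|P_tf-F_t(\pi_t)\|\le CL^{-1/2}|F_t|+CL^{-M}.
\]
\end{proposition}

\begin{proof}
Let $J:=2M$. For $0\le j\le J$, set $s_j:=tL^{-3(J-j)}$ and $\nu_j:=\|P_{s_j}f\|$. For $j<J$, we apply Lemma~\ref{lem:step} first to the pair $(s_j,s_{j+1})$ and then to $(s_j,t)$:
\[
\nu_{j+1}\le|F_{s_j}|+CL^{-1/2}\nu_j+CL^{-J}\le|F_t|+2CL^{-1/2}\nu_j+2CL^{-J}.
\]
Since $\nu_0\le1$, induction gives $\nu_{J-1}\le C|F_t|+CL^{-(J-1)/2}$. A last application of the lemma, to $(s_{J-1},t)$, yields
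\[
\|P_tf-F_t(\pi_t)\|\le CL^{-1/2}\nu_{J-1}+CL^{-J}\le CL^{-1/2}|F_t|+CL^{-J/2}.\qedhere
\]
\end{proof}

\section{The mild formulation}

We now assume \eqref{eq:H}. It implies that
\begin{equation}\label{eq:scales}
\log\tau\sim\ell,\qquad\log(T/\tau)=O(\sqrt\ell\,),\qquad\ell\eps\tau+\eps^2T\tau+\ell^2\tau/T\to0.
\end{equation}
The block argument will require a localized process. In this section, spins therefore flip at the rates \eqref{eq:general} inside a set $D\subset\Z^2$ and are frozen outside it. We define
\[
D':=\{y:\dist(y,D^c)\ge\ell\sqrt\tau\}\qquad\text{and}\qquad\Lambda:=\{y:\dist(y,D^c)\ge2\ell\sqrt\tau\}.
\]
Both sets equal $\Z^2$ if $D=\Z^2$. All estimates are uniform in $D$ and in the initial configuration. We write $(\cF_t)$ for the natural filtration and $f_y(\sigma):=f(\sigma(y+\cdot))$.

\begin{lemma}\label{lem:short}
Let $f$ depend only on the spins in $\cN$. For all $y\in D'$, $s\ge0$, and $t\le\tau$,
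\begin{equation}\label{eq:short}
\big|\E[f_y(\sigma_{s+t})\mid\cF_s]-P_tf_y(\sigma_s)\big|\le C\eps t\|f\|.
\end{equation}
Consequently,
\begin{equation}\label{eq:activity}
\E\,c_y(\sigma_s)\le C/\ell\qquad\text{for all }y\in D'\text{ and }s\ge\sqrt\tau.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cL$ and $\cL^{\mathrm v}$ be the generators of our process and of the voter model. On monomials,
\[
|(\cL-\cL^{\mathrm v})\sigma^A|\le C|A|\big(\eps+\mathbf 1\{A\not\subset D\}\big).
\]
By \eqref{eq:dual} and \eqref{eq:hk3}, it follows that for $w\le\tau$,
\[
|(\cL-\cL^{\mathrm v})P_wf_y|\le C(\eps+e^{-c\ell^2})\|f\|\le C\eps\|f\|.
\]
Duhamel's formula now gives \eqref{eq:short}. Next, $c_y\le n_y/4+C\eps$, and $P_t(n_y/4)\le Q_t(\{0,e_1\})$ by duality. So \eqref{eq:activity} follows from \eqref{eq:CMP} and \eqref{eq:short} with $t=\sqrt\tau$.
\end{proof}

We record two consequences. First, we combine \eqref{eq:short} with Proposition~\ref{prop:local} for some $M>K$. Using \eqref{eq:H} and \eqref{eq:scales}, we find
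\begin{equation}\label{eq:replace}
\eps T\,\E[f^\eps_y(\sigma_{s+\tau})\mid\cF_s]=F(\sbar_s(y))+o(1)
\end{equation}
uniformly in $s\ge0$, $y\in D'$, and the configuration. Second, take $D=\Z^2$ and $f=\mathbf 1\{\sigma(0)\ne\sigma(e_1)\}$. Then $(P_\tau f)^\circ=\frac12Q_\tau(\{0,e_1\})(1-u^2)$, and the same two results give
\begin{equation}\label{eq:rho}
\sup_{m_0}\ \sup_{t\ge0}\Big|\frac{2\ell}\pi\rho(t+\tau)-\E\big[1-\sbar_t(0)^2\big]\Big|\to0.
\end{equation}

We can now compare the spin system with \eqref{eq:RD}. Let $\zeta$ be the exit time of $X$ from $\Lambda$, and let $\kappa$ be the Lipschitz constant of $F$ on $[-1,1]$. Since $F(\pm1)=0$, solutions of \eqref{eq:RD} that start in $[-1,1]$ remain there.

\begin{proposition}\label{prop:mild}
Let $v$ solve \eqref{eq:RD} on $\Z^2$ with $v_0=\sbar_0$. For each $S>0$, as $\eps\to0$,
\[
\sup_{D,\,\sigma_0}\ \sup_{t\le ST,\ x\in\Lambda}\E\Big(|\sbar_t(x)-v_t(x)|-2e^{\kappa t/T}\mathrm P_x(\zeta\le t)\Big)_+\to0.
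\]
\end{proposition}

\begin{proof}
For $z\in D$, we have
\[
\mathrm d\sigma_s(z)=\big[\Delta\sigma_s(z)+\eps f^\eps_z(\sigma_s)\big]\dd s+\mathrm dM_s(z),
\]
where the $M(z)$ are orthogonal martingales with $\mathrm d\langle M(z)\rangle_s=4c_z(\sigma_s)\dd s$. We set $M(z):=0$ for $z\notin D$.

Let $k_t(x,y):=\mathrm P_x(X_t=y,\ \zeta>t)$. For a spacetime function $w$, let
\[
\mathsf H_tw(x):=\mathrm E_x\,w_{t-\zeta\wedge t}(X_{\zeta\wedge t}),
\]
where only the walk is averaged. This is the solution of the heat equation in $\Lambda$ with the initial and boundary values of $w$. Fix $t\le ST$ and $x\in\Lambda$, and define $\phi_s(z):=(k_{t-s}p_\tau)(x,z)$. Then
\begin{equation}\label{eq:phi}
0\le\phi_s(z)\le p_{\tau+t-s}(x-z)\qquad\text{and}\qquad\sum_{z\notin D'}\phi_s(z)\le Ce^{-c\ell^2},
\end{equation}
by \eqref{eq:hk3}. We apply $p_\tau$ to the equation for $\sigma$ and use Duhamel's formula in $\Lambda$:
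\begin{equation}\label{eq:duhamel}
\sbar_t(x)=\mathsf H_t\sbar(x)+\eps\int_0^t\sum_{z\in D'}\phi_s(z)f_z^\eps(\sigma_s)\dd s+\sum_z\int_0^t\phi_s(z)\dd M_s(z)+O(Te^{-c\ell^2}).
\end{equation}

We treat the martingale term first. By \eqref{eq:phi} and \eqref{eq:hk1}, $\sum_z\phi_s(z)^2\le C/(\tau+t-s)$. We use \eqref{eq:activity} for $s\ge\sqrt\tau$ and $z\in D'$, and the boundedness of the rates otherwise. The second moment of the martingale term is then at most
\[
\frac C{\sqrt\tau}+\frac C\ell\log\Big(1+\frac{ST}\tau\Big)+CTe^{-c\ell^2},
\]
which tends to zero by \eqref{eq:scales}.

In the drift term, the times $s<\tau$ contribute $O(\eps\tau)$. For $s\ge\tau$, let
\[
Z_s:=\sum_{z\in D'}\phi_s(z)\big(f_z^\eps(\sigma_s)-\E[f_z^\eps(\sigma_s)\mid\cF_{s-\tau}]\big).
\]
These variables are bounded, and $\E Z_sZ_{s'}=0$ when $|s-s'|\ge\tau$. Hence $\eps\int_\tau^{t\vee\tau}Z_s\dd s$ has second moment $O(\eps^2T\tau)=o(1)$. By \eqref{eq:replace} and \eqref{eq:phi}, the drift term therefore equals
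\[
\frac1T\int_0^{(t-\tau)_+}k_{t-\tau-s}\,p_\tau[F(\sbar_s)](x)\dd s
\]
up to an error that vanishes in $L^1$. The measure $(k_wp_\tau-k_{w+\tau})(x,\cdot)$ is nonnegative and has mass $\mathrm P_x(w<\zeta\le w+\tau)$. The integral of this mass over $w\ge0$ is at most $\tau=o(T)$. So \eqref{eq:duhamel} becomes
\begin{equation}\label{eq:approxmild}
\sbar_t(x)=\mathsf H_t\sbar(x)+\frac1T\int_0^tk_{t-s}[F(\sbar_s)](x)\dd s+\mathcal E_t(x),
\end{equation}
where $\E|\mathcal E_t(x)|\to0$ uniformly.

The function $v$ satisfies \eqref{eq:approxmild} with no error. Thus $d:=|\sbar-v|$ obeys
\[
d_t(x)\le2\mathrm P_x(\zeta\le t)+\frac\kappa T\int_0^tk_{t-s}d_s(x)\dd s+|\mathcal E_t(x)|.
\]
Let $d^*_t(x):=2e^{\kappa t/T}\mathrm P_x(\zeta\le t)$. The Markov property gives $k_{t-s}d_s^*(x)\le2e^{\kappa s/T}\mathrm P_x(\zeta\le t)$, so
\[
d_t^*(x)\ge2\mathrm P_x(\zeta\le t)+\frac\kappa T\int_0^tk_{t-s}d^*_s(x)\dd s.
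\]
We subtract these inequalities and apply Gr\"onwall's lemma to $\sup_{x\in\Lambda}\E(d_t(x)-d_t^*(x))_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
The convergence is Proposition~\ref{prop:mild} with $D=\Z^2$.

Now let $F$ be a polynomial of degree at most $n$ that vanishes at $\pm1$. For $2\le j\le n$, choose a set $E_j\subset\Z^2\setminus\{0,e_1\}$ of $j-2$ points, and let
\[
\chi^{(j)}(\sigma):=\mathbf 1\{\sigma(0)\ne\sigma(e_1)\}\,\sigma(0)\,\sigma^{E_j}.
\]
The associated drift is $f^{(j)}=\sigma^{E_j\cup\{0,e_1\}}-\sigma^{E_j}$. The polynomial $G_j:=(P_\tau f^{(j)})^\circ$ vanishes at $\pm1$, has the parity of $j$, and satisfies $|G_j|\le2$. It has degree $j$ and leading coefficient $Q_\tau(E_j\cup\{0,e_1\})$. Solving a triangular system and using \eqref{eq:CMP}, we can write $F=\sum_j\xi_jG_j$ with $|\xi_j|\le\ell^K$ for some $K$.

Then $\chi^\eps:=\ell^{-K}\sum_j\xi_j\chi^{(j)}$ and $T:=\ell^K/\eps$ satisfy \eqref{eq:H}. The rates are nonnegative for small $\eps$ because $|\chi^\eps|\le Cn_0$. If $F$ is odd, then only odd $j$ occur, and the corresponding $\chi^{(j)}$ are invariant under $\sigma\mapsto-\sigma$.
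\end{proof}

For independent initial spins, $\sbar_0(x)$ has mean $m_0$ and variance $O(1/\tau)$. Also, $m(t)=\E\sbar_t(0)$ by translation invariance. So Theorem~\ref{thm:hydro} and Gr\"onwall's lemma show that
\begin{equation}\label{eq:ODE}
m(sT)\to u(s)\quad\text{for all }s\ge0,\qquad\text{where }u'=F(u)\text{ and }u(0)=m_0.
\end{equation}
The convergence is locally uniform in $s$.

\section{The block argument}

In this section we prove Theorem~\ref{thm:long}. Reversing all spins preserves its hypotheses, so it suffices to bound $\sbar_t(0)$ from above. We may assume that $u_+<1$. Then $W$ is a polynomial that exceeds $W(u_+)$ on $(u_+,1]$. Hence every $\theta>u_+$ close enough to $u_+$ satisfies
\begin{equation}\label{eq:theta}
F(\theta)<0\qquad\text{and}\qquad W>W(\theta)\ \text{ on }(\theta,1].
\end{equation}
We fix such a $\theta$. Given $R>0$, let $N:=\lfloor R\sqrt T\rfloor$ and $B_j:=\{x\in\Z^2:|x|_\infty\le jN\}$. We first show that the region below $\theta$ spreads, using a barrier of Aronson--Weinberger type \cite{AW}.

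\begin{lemma}\label{lem:spread}
There exist $R,S,\gamma>0$ such that the following holds for small $\eps$. If $v$ solves \eqref{eq:RD} with $|v_0|\le1$ and
\[
\frac1{|B_1|}\sum_{x\in B_1}(v_0(x)-\theta)_+\le2\gamma,
\]
then $v_t\le\theta-\gamma$ on $B_4$ for all $t\in[ST,3ST]$.
\end{lemma}

\begin{proof}
Let $\psi$ solve $\frac14\psi''+\mu\psi'+F(\psi)=0$ with $\psi(0)=\theta$ and $\psi'(0)=0$. By \eqref{eq:theta}, $\psi''(0)>0$. When $\mu=0$, we have $\frac18(\psi')^2=W(\psi)-W(\theta)$. So $\psi$ reaches $1$ at a finite point $z_1$, and $\psi'>0$ on $(0,z_1]$. By continuous dependence, the same is true for some $\mu>0$, which we fix. We extend $\psi$ by $\theta$ on $(-\infty,0]$ and by $1$ on $[z_1,\infty)$.

Let $R_0:=1/(2\mu)$ and $w(s,y):=\psi(|y|-R_0-\mu s/2)$ for $y\in\R^2$. Where $\theta<w<1$,
\[
\partial_sw-\tfrac14\nabla^2w-F(w)=\Big(\frac\mu2-\frac1{4|y|}\Big)\psi'\ge0.
\]
Moreover, $F(\theta)<0=F(1)$, the junction at $0$ is $C^1$, and the kink at $z_1$ is concave. Thus $w$ is a supersolution.

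Set $R:=R_0+z_1$. Let $U$ solve $\partial_sU=\frac14\nabla^2U+F(U)$ with initial value $\theta$ on $[-R,R]^2$ and $1$ elsewhere. By comparison, $U\le\theta$ on the open cone $\{s>0,\ |y|<R_0+\mu s/2\}$. The inequality is strict, since an interior maximum equal to $\theta$ would force $F(\theta)\ge0$. Choose $S$ with $\mu S/2>6R$. By compactness, there exists $\gamma'>0$ such that $U\le\theta-3\gamma'$ on $[S,3S]\times[-4R,4R]^2$.

Let $V$ solve \eqref{eq:RD} with initial value $\theta$ on $B_1$ and $1$ elsewhere. By the local central limit theorem and Gr\"onwall's lemma, $V_{sT}(\lfloor\sqrt Ty\rfloor)\to U(s,y)$ locally uniformly on $(0,\infty)\times\R^2$. So for small $\eps$, we have $V_t\le\theta-2\gamma'$ on $B_4$ for $t\in[ST,3ST]$. For such $t$, comparison and \eqref{eq:hk1} give
\[
(v_t-V_t)_+\le e^{\kappa t/T}p_t\big[(v_0-\theta)_+\mathbf 1_{B_1}\big]\le C\gamma,
\]
where $C$ does not depend on $\gamma$ or $\eps$. We choose $\gamma\le\gamma'$ so that $C\gamma\le\gamma'$.
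\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Call a configuration $\sigma$ \emph{good} if
\[
\frac1{|B_1|}\sum_{x\in B_1}(\sbar(x)-\theta)_+\le\gamma.
\]
Lowering spins preserves goodness. Since $\ell\sqrt\tau=o(\sqrt T)$, \eqref{eq:hk3} provides $j\ge5$, independent of $\eps$, such that $D:=B_j$ satisfies
\[
2e^{3\kappa S}\,\mathrm P_x(\zeta\le3ST)\le\gamma\qquad\text{for all }x\in B_4.
\]

Suppose that $\sigma_0$ is good. Let $\sigma^D$ be the process that starts from $\sigma_0$ in $D$ and is frozen at $+1$ outside $D$. We build $\sigma$ and $\sigma^D$ from the same marked Poisson clocks. Then $\sigma_t\le\sigma_t^D$ by attractiveness, and $\sigma^D$ uses only the clocks in $D$. On $B_1$, we have $\sbar_0^D\le\sbar_0+o(1)$. So Lemma~\ref{lem:spread} and Proposition~\ref{prop:mild} imply that
\begin{equation}\label{eq:block}
\sup_{\sigma_0\text{ good}}\ \sup_{t\in[ST,3ST],\ x\in B_4}\E\big(\sbar^D_t(x)-\theta\big)_+\to0.
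\end{equation}
Say that the block \emph{succeeds} if both translates $\sigma^D_{ST}(\cdot\pm3Ne_1)$ are good. By \eqref{eq:block} and Markov's inequality, this has probability $1-o(1)$. On success, the same translates of $\sigma_{ST}$ are good.

We return to independent initial spins. For $i\in\Z$ and $n\ge0$ with $i+n$ even, call $(i,n)$ good if $\sigma_{nST}(\cdot+3Nie_1)$ is good. Call $(i,n)$ closed if it is good and the corresponding spacetime translate of the block fails, and open otherwise. If $(i,n)$ is good and open, then both $(i\pm1,n+1)$ are good.

Given the history up to time $nST$, each site of level $n$ is open with probability $1-o(1)$, and these events have a range of dependence that is bounded in $\eps$. A field with a fixed range of dependence and marginals tending to one dominates a product field with density tending to one \cite{LSS}. We apply this level by level. The open sites then contain those of an independent oriented site percolation of density $1-o(1)$, which is also independent of $\sigma_0$.

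For small $\eps$, the site $(i,0)$ is good whenever $\sigma_0\equiv-1$ on $B_2+3Nie_1$, because $\theta>-1$. For even $i$, these events are independent and have a common positive probability. We use two standard facts about oriented percolation \cite{Dur}. Its survival probability tends to one with the density, and on survival the size of the $n$th generation tends to infinity. Applying these facts to the backward cluster of $(0,2n)$, we obtain
\[
\liminf_{n\to\infty}\PP(\sigma_{2nST}\text{ is good})\ge1-o(1),
\]
where the error does not depend on $m_0$.

Every large $t$ lies in an interval $[(2n+1)ST,(2n+3)ST]$. So the Markov property at time $2nST$ and \eqref{eq:block} give
\[
\sup_{m_0}\ \limsup_{t\to\infty}\E(\sbar_t(0)-\theta)_+\to0.
\]
We conclude by letting $\theta\downarrow u_+$.
\end{proof}

\section{The critical window}

We return to the rules \eqref{eq:model}, so $\cN$ consists of the origin and its four neighbors. Rules close to $\rv$ are increasing in $n$. They are therefore attractive, with or without a field. For $q\in\R^4$, we set $q_0:=0$ and $f^q(\sigma):=-2\sigma(0)q_{n_0(\sigma)}$.

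\begin{lemma}\label{lem:symbol}
There are linear functionals $\beta_t$ and $\Gamma_t$ on $\R^4$ such that
\begin{equation}\label{eq:symbol}
(P_tf^q)^\circ(u)=(1-u^2)\big(\beta_t(q)u^3-\Gamma_t(q)u\big).
\end{equation}
We have $\beta_t(q)=\frac18b(q)Q_t(\cN)$. As $t\to\infty$, $|\Gamma_t(q)|\le C|q|_\infty(\log t)^{-3}$ and $\Gamma_t(g)\sim c(\log t)^{-3}$ for some $c>0$.
\end{lemma}

\begin{proof}
The symbol is odd, has degree at most five, and vanishes at $\pm1$. So it has the form \eqref{eq:symbol}, and its coefficients of $u^5$ and $u^3$ are $-\beta_t$ and $\beta_t+\Gamma_t$.

For a neighbor $y$ of the origin, let $I_y:=\frac12(1-\sigma(0)\sigma(y))$. Then $\binom{n_0}j$ is the $j$th elementary symmetric polynomial in the $I_y$. In Newton's expansion of $q_n$ in the basis $\binom nj$, the coefficient of $\binom n4$ is $b(q)$. Hence the degree-five part of $f^q$ is $-\frac18b(q)\sigma^\cN$, and \eqref{eq:dual} gives the formula for $\beta_t$.

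If $A\subset\cN$ and $|A_t|=3$, then some three of the walks from $\cN$ have not met. So the bound on $\Gamma_t(q)$ follows from \eqref{eq:CMP}. Finally, $g_n=3n-2\binom n2$. Thus $f^g$ has degree three, with cubic part $\sum_{\{y,z\}}\sigma^{\{0,y,z\}}$, where the sum runs over pairs of neighbors of the origin. It follows that $\Gamma_t(g)=\sum_{\{y,z\}}Q_t(\{0,y,z\})$, and we use \eqref{eq:CMP} once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
We define
\[
T:=\frac1{\eps|\beta_\tau(q)|},\qquad a_\eps:=-\frac{\Gamma_\tau(q)}{\Gamma_\tau(g)},\qquad\lambda_\eps:=\frac{|\beta_\tau(q)|}{\Gamma_\tau(g)},\qquad h_\eps:=\frac2{TQ_\tau(\{0,e_1\})}.
\]
By Lemma~\ref{lem:symbol} and \eqref{eq:CMP}, $T\sim c\,\eps^{-1}\ell^{10}$, and the other three quantities have the stated sizes.

A field $h$ adds $\frac h2n_0\mathbf 1\{\sigma(0)=-1\}$ to the drift at the origin. The mean of this function at time $\tau$ under $\E^{\mathrm v}_u$ is $\frac h2Q_\tau(\{0,e_1\})(1-u^2)$. So the rule \eqref{eq:window} in the field $\eta h_\eps$ satisfies \eqref{eq:H} with
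\[
\eps TF^\eps(u)=F(u)=(1-u^2)\big(\sgn b(q)\,u^3-\alpha u+\eta\big).
\]
The potential is $W_\eta=W_0-\eta G$, where $W_0$ is even and $G(u):=u-u^3/3$.

We check that $u_*$ is the largest minimizer of $W_0$. If $b(q)<0$ and $\eta=0$, then $F>0$ on $(0,u_*)$ and $F<0$ on $(u_*,1)$, which proves the claim. If $b(q)>0$, then $W_0$ has no local minimum in $(0,1)$. The claim then follows from
\[
W_0(0)-W_0(1)=\tfrac1{12}-\tfrac\alpha4.
\]

Now let $u_\eta$ be any minimizer of $W_\eta$ with $\eta>0$. Comparing with $u_*$, we find $G(u_\eta)\ge G(u_*)$. Since $G$ is strictly increasing on $[-1,1]$, we have $u_\eta\ge u_*$. Every limit point of $u_\eta$ as $\eta\downarrow0$ minimizes $W_0$, so $u_\eta\to u_*$. Thus \eqref{eq:phase} follows from Theorem~\ref{thm:long} and \eqref{eq:rho}.

When $\eta=0$, we have $u_\pm=\pm u_*$. The same two results then give
\begin{equation}\label{eq:coexist}
\inf_{m_0}\ \liminf_{t\to\infty}\frac{2\ell}\pi\rho(t)\ge1-u_+^2-o(1),
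\end{equation}
which proves coexistence if $u_*<1$. If $u_*=0$, they give \eqref{eq:phase} in zero field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose that (i) and (ii) both fail along a sequence of admissible rules with $\eps\to0$. Let $q:=(r-\rv)/\eps$, so that $F^\eps=(P_\tau f^q)^\circ$. By Lemma~\ref{lem:symbol} and \eqref{eq:CMP},
\[
c\ell^{-K-10}\le|F^\eps|\le C\ell^{-3}.
\]
Set $T:=1/(\eps|F^\eps|)$. Along a subsequence, \eqref{eq:H} holds, with a larger $K$, for a nonzero polynomial
\[
F(u)=u(1-u^2)(\beta u^2-\Gamma).
\]
The potential $W$ is even. If $u_+<1$, then Theorem~\ref{thm:long} and \eqref{eq:rho} give \eqref{eq:coexist}. So (i) holds for small $\eps$, a contradiction.

Hence $1$ minimizes $W$. We claim that $F>0$ on $(1/\sqrt3,1)$. If $\beta>0$, this follows from
\[
0\le W(0)-W(1)=\tfrac\beta{12}-\tfrac\Gamma4.
\]
If $\beta\le0$, we note that $F$ is positive just to the left of the minimizer $1$. Since $\beta u^2-\Gamma$ is nonincreasing on $(0,1)$, $F$ is positive on this entire interval.

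Because $3/5>1/\sqrt3$, the solution $u$ in \eqref{eq:ODE} with $m_0=3/5$ tends to $1$. Fix $s\ge1$ with $u(s)>1-\delta/4$, and let $t:=sT$. For small $\eps$, we have $t\ge1/\eps$, and both $m(t)$ and $m(t-\tau)$ exceed $1-\delta/4$. Since $\log t\sim\ell$ and $1-z^2\le2(1-z)$, \eqref{eq:rho} yields
\[
\rho(t)\log t\le\pi\big(1-m(t-\tau)\big)+o(1)\le\delta.
\]
Thus (ii) holds, which is again a contradiction.
\end{proof}

We end by verifying that a transition does occur among the rules covered by Theorem~\ref{thm:dichotomy}.

\begin{remark}\label{rem:segment}
Let $q=(0,0,0,1)$ or $q=(0,0,1,1)$, so that $b(q)=1$ or $b(q)=-3$. Fix $a_1>\limsup_{\eps\downarrow0}|a_\eps|$. For small $\eps$, Theorem~\ref{thm:dichotomy} applies to every rule $\rv+\eps(q+ag)$ with $0\le a\le a_1$.

At $a=a_1$, Lemma~\ref{lem:symbol} shows that \eqref{eq:H} holds with $T=1/(\eps\Gamma_\tau(q+a_1g))$ and $F(u)=-u(1-u^2)$. By Theorem~\ref{thm:long} and \eqref{eq:rho}, this rule coexists and satisfies $\limsup_{t\to\infty}|m(t)|=o(1)$.

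At $a=0$, the dynamics consists of voter moves together with majority moves at rate $\eps$. In a majority move, each neighbor has weight $1$, and the spin itself has weight $3$ or $1$, respectively. Given the moves, $\sigma_t(0)$ is therefore an odd increasing function of finitely many initial spins. Let $\Phi(p)$ be the probability that this function equals $1$ when each of these spins does so independently with probability $p$. Then $\Phi(1/2)=1/2$, and the Moore--Shannon inequality \cite{MS} states that $p(1-p)\Phi'\ge\Phi(1-\Phi)$. Hence $\Phi(p)\ge p$ for $p\ge1/2$. So this rule satisfies $m(t)\ge m_0$ for all $t$ whenever $m_0\ge0$.
\end{remark}

\end{document}
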